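# Multi-Covering General Metrics with Small Demands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Metric Multi-Cover problem (MMC). Each client has to lie in a prescribed number of balls centred at distinct servers, at most $k$ balls may be used, and the sum of the $\alpha$-th powers of the radii is to be minimized. In general metrics the published polynomial-time algorithms achieve only constant factors. For $\alpha>1$, even with unit demands, the known approximation scheme [Bandyapadhyay and Varadarajan, ISAAC 2016] needs quasi-polynomial time and $(1+\varepsilon)k$ balls. We give a randomized polynomial-time approximation scheme (PTAS) that uses at most $k$ balls, for every metric, every fixed $\alpha\ge1$, and every fixed bound on the demands. We also show that a bound on the demands is necessary: without one, it is NP-hard to approximate MMC within $3^\alpha-\varepsilon$.

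## 1 Introduction

Covering points by balls is a basic task in clustering and facility location. In wireless networks the balls are transmission ranges, and a range $r$ costs $r^\alpha$ units of energy [18]. To tolerate failures, one asks that each client be in range of several transmitters [1,5,6]. With a limit on the number of balls, the same problem includes clustering to minimize the sum of radii or of squared radii [9,14].

**Definition 1.** An instance of *Metric Multi-Cover* (MMC) consists of clients $P$, servers $F$, a metric $d$ on the $n$ points of $P\cup F$, a positive integer *demand* $q(p)$ for each client, and a budget $k$. A *ball* is a pair $(c,r)$ with $c\in F$ and $r\ge0$. It *covers* $p$ if $d(c,p)\le r$, and it costs $r^\alpha$, where $\alpha\ge1$ is a constant. A set of balls *satisfies* $p$ if it covers $p$ from at least $q(p)$ distinct servers. It is a *cover* if it satisfies every client. The task is to find a cover with at most $k$ balls whose total cost is the minimum possible value $\mathrm{OPT}$.

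In Euclidean spaces of fixed dimension the problem without a budget has a PTAS, both for unit demands [7] and for arbitrary demands [17]. Much less is known in general metrics. Bhowmick, Inamdar and Varadarajan [5] obtained the ratio $2\cdot144^\alpha$ without a budget, and $4\cdot540^\alpha$ with a budget and uniform demands. For unit demands, Bandyapadhyay and Varadarajan [2] gave a quasi-polynomial time $(1+\varepsilon)$-approximation, which may use $(1+\varepsilon)k$ balls.

The question we address is whether MMC has a PTAS without any assumption on the metric. To our knowledge, for $\alpha>1$ and for demands above one, no approximation scheme that respects the budget has been published even with quasi-polynomial running time.

### 1.1 Our results

Our main result answers the question positively when the demands are bounded.

**Theorem 1.** *Fix $\alpha\ge1$. There is a randomized algorithm that, given $\varepsilon\in(0,1)$ and a feasible instance of MMC with demands at most $\kappa$, computes a cover with at most $k$ balls. With probability at least $1/2$ its cost is at most $(1+\varepsilon)\mathrm{OPT}$. The running time is $n^M$ for some $M=2^{(\kappa/\varepsilon)^{O(1)}}$.*

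Already for unit demands, this removes both the quasi-polynomial running time and the extra balls from [2]. For the sum of squared radii it improves the ratio $11.078$ of Friggstad and Jamshidian [14] to $1+\varepsilon$. We count arithmetic operations, including $\alpha$-th powers, at unit cost. For integer $\alpha$ and rational distances all numbers involved have polynomial length.

Our second result shows that the bound on the demands cannot be dropped. This is in contrast to Euclidean spaces of fixed dimension [17].

**Theorem 2.** *For all $\alpha\ge1$ and $\varepsilon>0$ it is NP-hard to approximate MMC within $3^\alpha-\varepsilon$, even if all demands are equal and $k=|F|$.*

### 1.2 Techniques

Our starting point is the work of Disser, Feldmann, Klimm and Könemann [11] on TSP and Steiner Tree in graphs of highway dimension 1. In those graphs the hubs of every scale are locally sparse. The authors turn this into a hierarchy of components, each of which communicates with the outside through few hubs. They remove the small scales by contracting the components formed by short edges, and then apply dynamic programming.

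We apply this idea to metrics that have no hubs at all. What is locally sparse here is the *solution*: if a region of radius $R$ contains too many balls, then $\kappa$ balls of radius $2R$ can replace them. Three obstacles have to be overcome.

1. *The solution is unknown.* We compute substitute hubs, at the places where satisfying the nearby clients is expensive. A ball far from such places can be replaced cheaply. Close to the remaining balls, the sparsity of the solution forces the hubs to be sparse. A random partition grown from the hubs therefore rarely cuts a ball.

2. *The interfaces are too large.* One hub per level, as in [11], would give $n^{\Theta(\log n)}$ states in our setting. We enlarge the large balls slightly so that they contain whole cells of the partition. The interface of a cell is then a set of fewer than $\kappa$ servers.

3. *A ball that is cut is counted several times against the budget.* We first free some of the budget by merging balls. This does not pay for cutting the possibly very many balls of negligible cost. These are protected by contracting the components formed by short edges, as in [11].

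### 1.3 Related work

For unit demands and no budget, the primal-dual algorithm of Charikar and Panigrahy [9] has ratio $3^\alpha$. For multi-covering in the plane, ratios linear in the largest demand [1,4] were improved to a constant [6] and then to $1+\varepsilon$ [17]. If $\alpha$ may be as large as $\log n$, a logarithmic factor is unavoidable under standard assumptions [2].

The case $\alpha=1$ with unit demands, which Theorem 1 includes, has received the most attention. It is NP-hard and has a quasi-polynomial time approximation scheme [15]. The published polynomial-time ratios are $3.504$ [9], $3.389$ [14] and $3+\varepsilon$ [8], and there is an approximation scheme parameterized by $k$ [16]. As explained in [2], the structure used in [15] does not persist for $\alpha>1$.

Several of our tools come from earlier work. The outline of guessing large balls, partitioning and recursing is due to [15] and [2], as is the observation that optimal covers for unit demands have few large balls. Their partitions lose a factor of $\log n$, which is one reason for the quasi-polynomial time. Lemma 3 applies the method of [9] to the outer covers of [5,6]. The counting argument in Lemma 4 follows [3] and [2], and random partitions for low highway dimension appear in [13]. Lemma 5 is a form of the shifting technique [12].

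## 2 Structure of covers with small demands

Let $\kappa$ be the largest demand. We may assume $\kappa\le k\le|F|$. Covers of cost zero can be found separately for each location, so we also assume $\mathrm{OPT}>0$. Set
$$\delta=\varepsilon/3,\qquad \beta=\lceil4^\alpha\rceil\kappa,$$
and let $\Delta$ be the power of two with $\kappa(2\Delta)^\alpha\le\delta\,\mathrm{OPT}<\kappa(4\Delta)^\alpha$.

Given a length $\ell>0$, we put $\lambda=\ell^\alpha$ and define the *weight* of a ball as $w(c,r)=r^\alpha+\lambda$. Thus $\lambda$ is a price for using the budget. Costs and weights of sets of balls are sums.

**Definition 2.** A ball $(c,r)$ *lies in the region* $(z,R)$, where $z\in P\cup F$, if $d(z,c)+r\le R$. To *merge* a family of balls lying in $(z,R)$ is to replace it by balls of radius $2R$ at $\kappa$ of its servers, or at all of its servers if there are fewer.

Merging turns a cover into a cover. Every new ball covers every client that a removed ball covered, so such a client either keeps all its servers or is covered from $\kappa$ servers.

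We first find a near-optimal cover that is locally sparse and leaves part of the budget unused.

**Lemma 1.** *There are a power of two $\ell\in[\Delta/(2n),\Delta]$ and a cover $S$ with at most $k$ balls such that*

*(a) $\mathrm{cost}(S)\le(1+2\delta)\mathrm{OPT}$;*

*(b) for every $R\le\Delta$, the balls of $S$ lying in any region $(z,R)$ have weight at most $\beta(R^\alpha+\lambda)$;*

*(c) if $\ell<\Delta$, then $|S|\le k-\delta\,\mathrm{OPT}/\lambda$.*

*Proof.* Start with an optimal cover having at most one ball per server. We proceed in rounds. In the first round $\ell$ is the largest power of two that is at most $\Delta/n$, and $\ell$ doubles from round to round. A region $(z,R)$ with $R\le\Delta$ is *heavy* if the balls lying in it have weight more than $\kappa((2R)^\alpha+\lambda)$. In each round we merge all balls of a heavy region for as long as such a region exists. We stop as soon as the cost exceeds $(1+\delta)\mathrm{OPT}$, or when the round with $\ell=\Delta$ is complete. Let $S$ and $\ell$ be the final cover and length.

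A heavy region contains more than $\kappa$ balls, so every merge reduces their number and the process ends. A merge raises the cost by at most $\kappa(2\Delta)^\alpha\le\delta\,\mathrm{OPT}$, which gives (a).

A merge also lowers the weight. It therefore raises the cost by less than $\lambda$ times the number of balls saved. If $\ell<\Delta$, the cost has risen by more than $\delta\,\mathrm{OPT}$ in total. Since $\lambda$ only grows, (c) follows. The same estimate shows that the first round raises the cost by at most $n(\Delta/n)^\alpha\le\delta\,\mathrm{OPT}$, so we do not stop in that round.

At the start of the last round no region is heavy for the price $\lambda/2^\alpha$. The weight in a region $(z,R)$ with $R\le\Delta$ is then at most $2^\alpha\kappa((2R)^\alpha+\lambda/2^\alpha)\le\beta(R^\alpha+\lambda)$. It remains to see that no merge in this round increases it. This is clear if no new ball lies in $(z,R)$. If a new ball does, then by the triangle inequality all the removed balls lie in $(z,R)$ as well, and the weight drops. This proves (b). ∎

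From now on we fix $\ell$, $\lambda$ and $S$. Let $\sigma=\ell/(12\beta)$, and call a ball of $S$ *tiny* if its radius is at most $\sigma/2$. The other balls of $S$ have total weight at most
$$(1+(24\beta)^\alpha)\,\mathrm{cost}(S)\le W\cdot\mathrm{OPT},\qquad\text{where } W=2(1+(24\beta)^\alpha). \tag{1}$$
There is no such bound for the tiny balls. Instead we use that they cannot form long chains. Let $G_{\le\sigma}$ be the graph on the clients whose edges are the pairs at distance at most $\sigma$.

**Lemma 2.** *Suppose a path of $G_{\le\sigma}$ starts at $a$ and reaches a client at distance more than $\ell/2$ from $a$. Then it contains a client within distance $\ell/2$ of $a$ that no tiny ball covers.*

*Proof.* For $t=1,\dots,2\beta$, take the last client before the distance from $a$ first exceeds $3t\sigma$. Its distance from $a$ lies in $(3t\sigma-\sigma,\,3t\sigma]$ and is at most $\ell/2$. Together with $a$ we obtain $2\beta+1$ clients at pairwise distance more than $\sigma$.

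If tiny balls covered all of them, these balls would be distinct and would lie in the region $(a,\ell)$. By Lemma 1(b), at most $2\beta$ balls of $S$ lie there. ∎

A *subinstance* is a pair $I=(U,E)$ with $U\subseteq P$, $E\subseteq F$ and $|E|<\kappa$. One should think of $E$ as servers that already cover all of $U$. The subinstance has clients $U$, servers $F\setminus E$, and demands $q_I(p)=q(p)-|E|$. Nonpositive demands are always satisfied.

Further large balls may reduce these demands in some places. For $j\in\{0,\dots,\kappa-1\}$ we therefore define $U_j=\{p\in U:q_I(p)>j\}$. For $N\subseteq U$, let $f_j(N)$ be the least weight of a set of balls with servers outside $E$ that covers each $p\in N$ from at least $q_I(p)-j$ servers.

**Lemma 3.** *A number $v$ with $f_j(N)/(7^\alpha\kappa)\le v\le f_j(N)$ can be computed in polynomial time.*

*Proof.* We may assume $N\subseteq U_j$. Let $q'(p)=q_I(p)-j$, and let $\rho_p$ be the distance from $p$ to its $q'(p)$-th nearest server outside $E$. Consider only balls whose server is outside $E$ and whose radius is a client–server distance. Say that $(c,r)$ *serves* $p$ if $r\ge\max\{d(c,p),\rho_p\}$.

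Raise variables $y_p\ge0$ for $p\in N$, one after another, as far as the constraints
$$\sum_{p\text{ served by }b}y_p\le w(b)\quad\text{for all balls } b$$
allow. Let $v=\sum_p y_p$. In any solution for $f_j(N)$, each client is served by the ball of its farthest covering server. Hence $v\le f_j(N)$.

Every client is served by a ball whose constraint is tight. Scan the tight balls by nonincreasing radius, and keep a ball if it serves no client that an earlier kept ball serves. The kept balls have weight at most $v$. Each client $p$ can be assigned to a kept ball $(c,r)$ with $d(c,p)\le3r$ and $\rho_p\le r$.

For each kept ball $(c,r)$, take an assigned client $p$ with the largest $q'(p)$, and open balls of radius $7r$ at its $q'(p)$ nearest servers outside $E$. Each of them covers all clients assigned to $(c,r)$. Thus $f_j(N)\le7^\alpha\kappa v$. ∎

We use these estimates to choose hubs and to partition the clients around them. The partition does not depend on any solution, but it is good wherever some sparse solution exists. Let
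$$\tau=\lceil6\alpha+3\rceil,\qquad \gamma_0=96\tau+2^\tau .$$
For a scale $R$, let $N(y)$ denote the set of clients of $U$ within distance $R/64$ of $y$.

**Lemma 4.** *Let $I=(U,E)$ be a subinstance, $\theta\le(48\tau)^{-2}$ and $R\ge\ell/\theta$. In polynomial time one can sample a partition of $U$ into cells of diameter at most $R$ with the following properties.*

*(a) For every $j$, each component of $G_{\le\sigma}[U_j]$ of diameter at most $\ell$ is contained in one cell.*

*(b) Let $a\in U_j$, $s\in[\ell,\theta R]$ and $x=s/R$. Let $Z$ be a set of balls of radius at most $\theta R$ with servers outside $E$. Suppose $Z$ covers every $p\in U$ with $d(a,p)\le3R/4$ from at least $q_I(p)-j$ servers, and*
$$\beta^2w(Z)\le x^{-3\alpha-1}f_j(N(a)).$$
*Then the expected number of cells containing a client within distance $2s$ of $a$ is at most $1+\gamma_0\sqrt x$.*

*Proof.* Since $U_0\supseteq U_1\supseteq\cdots$, the components in (a) and the singletons of $U$ form a laminar family. We call its maximal members *atoms*, and fix a client in each atom as its *anchor*.

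For each $j$ and each $y\in U$, let $v_j(y)$ be the estimate of $f_j(N(y))$ from Lemma 3. Scan $U$ by nonincreasing $v_j$. A client becomes a *hub of type $j$* if its distance from all earlier hubs of this type exceeds $R/16$. Its *colour* is the smallest positive integer not used by an earlier hub of this type within distance $5R/8$. The hubs of one colour and one type form a *class*. We order the classes by colour, breaking ties by type.

Each class independently draws a radius $t=(2-u)R/8$. Here $u$ is the maximum of $\tau$ independent uniform variables on $[0,1]$, so $\Pr[u\le z]=z^\tau$ for $z\in[0,1]$. An atom goes to the first class that has a hub within distance $t$ of its anchor, and to this hub. Such a class exists, because every client is within $R/16$ of a hub. The hub is unique, because hubs of one class are more than $5R/8$ apart.

The atoms going to the same hub of the same class form a cell. Its diameter is at most $R/2+2\ell\le R$, and (a) holds by construction.

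For (b), there is a hub $y^*$ of type $j$ within distance $R/16$ of $a$ with $v_j(y^*)\ge v_j(a)$. Note that $v_j(a)>0$, since $a\in U_j$. Let $g$ be the colour of $y^*$. Counting $y^*$ itself, there are $g$ hubs $y$ of type $j$ within distance $5R/8$ of $y^*$ that have $v_j(y)\ge v_j(a)$.

The sets $N(y)$ of these hubs are within distance $3R/4$ of $a$, and are more than $R/32\ge2\theta R$ apart. So each ball of $Z$ meets at most one of them, and the balls meeting $N(y)$ have weight at least $f_j(N(y))\ge v_j(y)$. Hence $g\,v_j(a)\le w(Z)$. The position of the class of $y^*$ in the order is therefore at most
$$\kappa g\le\frac{7^\alpha\kappa^2\,w(Z)}{f_j(N(a))}\le x^{-3\alpha-1}.$$

The anchors of the atoms in question are within distance $3s$ of $a$. All of them are within distance $R/8$ of $y^*$, so none goes to a later class. Each class has at most one hub $y$ within distance $R/4+3s$ of $a$, and only this hub can receive one of them. Say that the class *absorbs* if $t\ge d(a,y)+3s$, and that it *splits* if $d(a,y)-3s\le t<d(a,y)+3s$. A class without such a hub does neither. The class of $y^*$ always absorbs. The number of cells is at most one plus the number of splitting classes before the first absorbing class.

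For a class with such a hub, put $z=2-8(d(a,y)+3s)/R$. The class absorbs if $u\le z$, and it splits if $z<u\le z+48x$. Recall that $48\tau\sqrt x\le1$. If $z\ge\sqrt x$, then
$$\Pr[\text{split}]\le\big((1+48\sqrt x)^\tau-1\big)\Pr[\text{absorb}]\le96\tau\sqrt x\,\Pr[\text{absorb}].$$
If $z<\sqrt x$, then $\Pr[\text{split}]\le(2\sqrt x)^\tau$.

The classes are independent, and only one class is the first to absorb. So the expected number of splitting classes before it is at most
$$96\tau\sqrt x+x^{-3\alpha-1}(2\sqrt x)^\tau\le\gamma_0\sqrt x. \qquad ∎$$

## 3 Approximation scheme

We now fix the remaining constants. Let $\gamma=2^{\alpha+3}\beta\gamma_0$, and let $\theta$ be the largest power of two with
$$\sqrt\theta\le\frac{\delta}{48\,\gamma\,W\beta^5}. \tag{2}$$
In particular Lemma 4 applies, and $\theta\le1/(2\kappa)$. Further let
$$A=4\beta\theta^{-\alpha},\qquad K=2^{\lceil16\alpha A/\delta\rceil},\qquad M_0=\Big\lceil\frac{4\beta A}{\delta}\Big(\frac{3K}{\theta}\Big)^\alpha\Big\rceil .$$
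For fixed $\alpha$ we have $M_0=2^{(\kappa/\varepsilon)^{O(1)}}$.

Assume for now that $\ell\le\theta\Delta/(3K)$. The other case is treated in Lemma 7. For an *offset* $o\in\{0,\dots,\log_2K-1\}$, define the scales
$$R_i=2^oK^i\ell/\theta\qquad(i=0,\dots,L),$$
where $L\ge0$ is the largest index with $3R_L\le\Delta$. Since $\ell\ge\Delta/(2n)$, we have $L=O(\log n)$.

The algorithm builds a tree whose nodes are subinstances. The root is $(P,\emptyset)$ and has level $L+1$. A node $(U,E)$ of level $i\ge1$ samples a partition by Lemma 4 with $R=R_{i-1}$, using fresh randomness. It has a child $(C,E')$ of level $i-1$ for every cell $C$ and every $E'$ with $E\subseteq E'\subseteq F$ and $|E'|<\kappa$.

A node is determined by its level, one of its clients, and the levels at which its fewer than $\kappa$ servers were added. The tree therefore has $n^{O(\kappa)}$ nodes.

**Definition 3.** A *structured cover* of a node of level 0 is a cover of its subinstance with at most $M_0$ balls. A structured cover of a node $(U,E)$ of level $i\ge1$ is a multiset consisting of

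- a set $B^+$ of at most $(\kappa+1)M_0$ balls with servers outside $E$, and
- for each cell $C$ with $|E_C|<\kappa$, a structured cover of the child $(C,E_C)$. Here $E_C$ consists of $E$ and the servers of those balls of $B^+$ that cover all of $C$.

By induction, a structured cover satisfies all clients of its subinstance. For every node and every $t\le k$ we can compute a cheapest structured cover with at most $t$ balls. We try all choices of $B^+$, with radii shrunk to client–server distances, and distribute the remaining balls among the children by a knapsack table. This takes time $n^{O(\kappa M_0)}$.

It remains to show that the root has a structured cover that is nearly as good as $S$ in both cost and size. We give each ball an allowance for what the recursion will do to it. Let $\Phi_0(r)=r^\alpha+\lambda$. For $i\ge1$ and $R=R_{i-1}$, call a ball *large* on level $i$ if $r>\theta R$, and *small* otherwise. Define
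$$\Phi_i(r)=\begin{cases}(r+3R)^\alpha+\lambda+\kappa(2R)^\alpha&\text{if } r>\theta R,\\[2pt] (1+\eta_i(r))\,\Phi_{i-1}(r)&\text{if } r\le\theta R,\end{cases}\qquad \eta_i(r)=\gamma\sqrt{\max\{r,\ell\}/R}.$$
The first line pays for enlarging a ball, and the second for the risk of cutting it.

To unfold this definition, let $h$ be the largest index below $i$ with $r>\theta R_h$, and put $e=(r+3R_h)^\alpha-r^\alpha+\kappa(2R_h)^\alpha$. If there is no such index, put $e=0$. The terms $\eta$ that occur form a geometric series with sum at most $2\gamma\sqrt\theta$. Hence
$$\Phi_i(r)=m\,(r^\alpha+\lambda+e)\quad\text{with}\quad1\le m\le1+4\gamma\sqrt\theta\le2. \tag{3}$$
As $R_h<r/\theta$, it follows that every ball $b$ of radius $r$ satisfies
$$w(b)\le\Phi_i(r)\le A\,w(b). \tag{4}$$

The balls of $S$ are already paid for, but only once. For a set $T\subseteq S$ we call the tiny balls of $T$ *passive*, and define the *price* of a ball $b$ of radius $r$ on level $i$ as
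$$\pi_i(b)=\begin{cases}0&\text{if $b$ is passive},\\ \Phi_i(r)-w(b)&\text{if $b\in T$ is not passive},\\ \Phi_i(r)&\text{if } b\notin T.\end{cases}$$
Let $\mathrm{Val}_i(I,T)$ be the least price of a cover of $I$. To ensure that minima exist, prices are minimized over a fixed finite set of radii. It consists of the client–server distances, the radii in $S$, and the numbers $2R_0,\dots,2R_L$.

**Lemma 5.** *For some offset, $\mathrm{Val}_{L+1}((P,\emptyset),S)\le\delta\,\mathrm{OPT}/2$.*

*Proof.* We bound the price of $S$ itself. By (3), a ball $b\in S$ that is not tiny has price at most $4\gamma\sqrt\theta\,w(b)+2e$. By (1) and (2), the first terms add up to at most $\delta\,\mathrm{OPT}/4$.

Since $R_h<r/\theta$, we have $e\le5\alpha\kappa R_h(4r/\theta)^{\alpha-1}$. For different offsets, the values $R_h$ are different powers of two below $r/\theta$, so their sum is less than $2r/\theta$. Thus the sum of $e$ over all offsets is at most $\alpha Ar^\alpha$. On average over the offsets, the second terms add up to at most $2\alpha A\,\mathrm{cost}(S)/\log_2K\le\delta\,\mathrm{OPT}/4$. ∎

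We fix such an offset. The *excess* of a multiset $Y$ of balls over $T\subseteq S$ is
$$\xi(Y,T)=\max\{0,\ \mathrm{cost}(Y)-\mathrm{cost}(T),\ \lambda(|Y|-|T|)\}.$$
It does not increase when $T$ grows. It is also subadditive: if $T_1$ and $T_2$ are disjoint, the excess of $Y_1\uplus Y_2$ over $T_1\cup T_2$ is at most $\xi(Y_1,T_1)+\xi(Y_2,T_2)$.

A set $T\subseteq S$ is *admissible* for a node $I=(U,E)$ of level $i\le L$ if $I$ has a cover with radii at most $R_i$, and every ball of $T$ has radius at most $R_i$ and covers a client of $U$. For the root, only $T=S$ is admissible.

**Lemma 6.** *Let $I=(U,E)$ be a node of level $i$, and let $T$ be admissible for it. Over the partitions sampled at this node and below it,*
$$\mathbb E\Big[\min_Y\xi(Y,T)\Big]\le\mathrm{Val}_i(I,T),$$
*where $Y$ ranges over the structured covers of the node.*

*Proof.* We use induction on $i$. Let $X$ be a cover of $I$ of least price $\pi_i$.

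*Step 1: there are few balls to guess.* Suppose $i\le L$. Then $U$ has diameter at most $R_i$, so $T$ lies in a region of radius $3R_i\le\Delta$. By Lemma 1(b), $w(T)\le2\beta(3R_i)^\alpha$.

By admissibility, a client $p\in U$ of largest demand has $q_I(p)$ servers outside $E$ within distance $R_i$. Balls of radius $2R_i$ at these servers form a cover of $I$. So (4) gives $\mathrm{Val}_i(I,T)\le2\kappa A(2R_i)^\alpha$, and
$$w(X)\le w(T)+\mathrm{Val}_i(I,T)\le4\beta A(3R_i)^\alpha.$$

If $i=0$, every ball has weight at least $\lambda\ge(\theta R_0/K)^\alpha$, and so $|X|\le M_0$. Then $X$ is a structured cover, and its excess is at most $w(X\setminus T)=\mathrm{Val}_0(I,T)$. This is the base case.

If $1\le i\le L$, every large ball has weight more than $(\theta R_i/K)^\alpha$, so $X$ has at most $M_0$ large balls. The same bound holds at the root. There Lemma 5 gives $\mathrm{cost}(X)\le3\,\mathrm{OPT}<3\kappa(4\Delta)^\alpha/\delta$, and large balls have radius more than $\theta\Delta/(3K)$.

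From now on let $i\ge1$ and $R=R_{i-1}$, and split $X$ into $X_{\rm large}$ and $X_{\rm small}$. We note that $X$ is locally sparse:
$$\text{the balls of $X$ lying in any region $(z,R)$ have weight at most } 3\beta AR^\alpha. \tag{5}$$
Those in $T$ have weight at most $2\beta R^\alpha$ by Lemma 1(b). The others have weight at most $\kappa A((2R)^\alpha+\lambda)\le\beta AR^\alpha$, since otherwise merging them would lower the price, by (4).

*Step 2: the guessed balls.* For each $(c,r)\in X_{\rm large}$ we grow a set $H(c)$ of servers outside $E$, starting from $\{c\}$. We add servers within distance $2\theta R$ of the current set, one at a time, until it has $\kappa$ members or no such server is left.

Let $B$ contain, for each $(c,r)\in X_{\rm large}$, the ball $(c,r+2R)$ and a ball of radius $R$ at every server of $H(c)$. We claim that
$$B\text{ satisfies every client of $U$ within distance $\theta R$ of a server of } B. \tag{6}$$
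Such a client $p$ is within distance $\theta R$ of some $H(c)$, and hence within $(2\kappa-1)\theta R\le R$ of all servers in $H(c)$. If $|H(c)|=\kappa$, we are done. Otherwise $H(c)$ contains the server of every small ball of $X$ that covers $p$. In that case $B$ covers $p$ from every server from which $X$ does.

Let $B^+$ arise from $B$ by increasing all radii by $R$. It has at most $(\kappa+1)M_0$ balls. If a ball of $B$ covers a client, its enlargement covers the whole cell of that client. Each large ball of radius $r$ contributes at most $\kappa+1$ balls to $B^+$, of total cost at most $\Phi_i(r)-\lambda$. Since $\lambda\le(2R)^\alpha$, we get
$$\xi(B^+,T\cap X_{\rm large})\le\pi_i(X_{\rm large}). \tag{7}$$

*Step 3: the remaining balls.* For small balls, define a price $\pi'$ in the same way as $\pi_i$, but with $(1+\eta_i(r)/2)\Phi_{i-1}(r)$ in place of $\Phi_i(r)$. Let $X'$ be a set of small balls such that $B\cup X'$ is a cover of $I$. Choose it with least price $\pi'$ and, subject to this, inclusion-minimal. As $X_{\rm small}$ is a candidate,
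$$\pi'(X')\le\pi'(X_{\rm small}). \tag{8}$$

Fix $b\in X'$, let $r$ be its radius, and put $s=\max\{r,\ell\}$ and $x=s/R\le\theta$. Let $j=j(b)$ be the number of servers at which $B$ has a ball covering all clients of $U$ that $b$ covers. By minimality, $b$ covers a client $a$ that $B$ does not satisfy. Hence $j<\kappa$ and $a\in U_j$. Let $n_b$ be the number of cells in which $b$ covers a client of $U_j$. We show that
$$\mathbb E[n_b]\le1+\gamma_0\sqrt x. \tag{9}$$

Suppose a ball $(c',r')\in X_{\rm large}$ covers a client within distance $R$ of $a$. Then $(c',r'+2R)\in B$ covers everything that $b$ covers. Consequently,
$$X_{\rm small}\text{ covers each $p\in U$ with $d(a,p)\le R$ from at least $q_I(p)-j$ servers.} \tag{10}$$
Let $Z$ consist of the balls of $X_{\rm small}$ lying in the region $(a,R)$. By (10), $Z$ has the covering property required in Lemma 4(b). By (5), $w(Z)\le3\beta AR^\alpha$.

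Next we claim that $f_j(N(a))\ge\sqrt x\,s^\alpha/A$. If $r\le\ell$, this holds because $f_j(N(a))\ge\lambda=s^\alpha$. Let $r>\ell$, and suppose that a solution $Q$ for $f_j(N(a))$ has smaller weight. Then all radii in $Q$ are below $r$, so its balls are small. Since $b$ is not passive, (4) gives
$$\pi'(Q)\le A\,w(Q)<\sqrt x\,r^\alpha\le\tfrac12\eta_i(r)\Phi_{i-1}(r)\le\pi'(b).$$

Moreover, replacing $b$ by $Q$ preserves the cover. Indeed, let $p\in U$ be covered by $b$ and not satisfied by $B$. Then $p\in N(a)$, so $Q$ covers $p$ from at least $q_I(p)-j$ servers. These are within distance $\theta R$ of $p$, so by (6) they are not servers of $B$. The set $B$ covers $p$ from $j$ further servers. This contradicts the choice of $X'$ and proves the claim.

Using $x\le\theta$ and (2), we obtain
$$\frac{\beta^2w(Z)}{f_j(N(a))}\le3\beta^3A^2x^{-\alpha-1/2}\le48\beta^5\sqrt\theta\;x^{-3\alpha-1}\le x^{-3\alpha-1}.$$
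All clients covered by $b$ are within distance $2s$ of $a$, so Lemma 4(b) yields (9).

*Step 4: the children.* For a cell $C$, define $E_C$ from $B^+$ as in Definition 3. Let $X_C$ consist of the balls $b\in X'$ that cover a client of $C\cap U_{j(b)}$ and whose server is not in $E_C$.

If $|E_C|<\kappa$, then $X_C$ is a cover of the child $(C,E_C)$. To see this, let $p\in C$. All servers from which $B$ covers $p$ belong to $E_C\setminus E$, so we are done if $B$ satisfies $p$. Otherwise $p\in U_{j(b)}$ for every $b\in X'$ that covers $p$. Each such ball is in $X_C$ or has its server in $E_C\setminus E$.

Put each $b\in X'\cap T$ into a set $T_C$, for exactly one of the $n_b$ cells counted in Step 3. The sets $T_C$ are admissible for the children. They are disjoint from each other and from $X_{\rm large}$. A ball $b\in X'$ of radius $r_b$ has price $\pi_{i-1}(b)$ in one of its cells, and price $\Phi_{i-1}(r_b)$ in each further one. Summing over the cells with $|E_C|<\kappa$ gives
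$$\sum_C\mathrm{Val}_{i-1}\big((C,E_C),T_C\big)\le\sum_{b\in X'}\Big(\pi_{i-1}(b)+(n_b-1)\Phi_{i-1}(r_b)\Big). \tag{11}$$
If $b$ is not passive, its term has expectation at most $\pi'(b)$, by (9) and $\gamma\ge2\gamma_0$.

Now let $b$ be passive, with $a$ and $j$ as in Step 3. The clients of $U_j$ that it covers lie in one component of $G_{\le\sigma}[U_j]$. If this component has diameter at most $\ell$, then $n_b=1$ by Lemma 4(a), and the term of $b$ is zero.

Otherwise Lemma 2 gives a client $p\in U_j$ within distance $\ell/2$ of $a$ that no tiny ball covers. By (10), some $b'=(c',r')\in X_{\rm small}$ covers $p$, and $b'$ is not passive. We charge the term of $b$ to $b'$. By (3) we have $\Phi_{i-1}(r_b)\le4\lambda$, so by (9) the expected charge is at most $4\lambda\gamma_0\sqrt{\ell/R}$.

Every ball charged to $b'$ belongs to $S$ and lies in the region $(c',r'+\ell)$, where $r'+\ell\le\Delta$. By Lemma 1(b) there are at most $2^\alpha\beta\,w(b')/\lambda$ such balls. The total expected charge to $b'$ is thus at most
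$$2^{\alpha+2}\beta\gamma_0\sqrt{\ell/R}\;w(b')\le\tfrac12\eta_i(r')\Phi_{i-1}(r')=\pi_i(b')-\pi'(b').$$
Together with (8), this shows that the right side of (11) has expectation at most $\pi_i(X_{\rm small})$.

Finally, condition on the partition of this node and apply the induction hypothesis to the children. Their structured covers and $B^+$ form a structured cover of $I$. By subadditivity, (7) and (11), its expected excess over $T$ is at most $\pi_i(X_{\rm large})+\pi_i(X_{\rm small})=\mathrm{Val}_i(I,T)$. ∎

If $\ell$ is large, the components of $G_{\le\sigma}$ already decompose the instance.

**Lemma 7.** *If $\ell>\theta\Delta/(3K)$, then a cover with at most $k$ balls and cost at most $\mathrm{cost}(S)$ can be computed in time $n^{O(M_0)}$.*

*Proof.* By (1), the number of balls of $S$ that are not tiny is at most $W\,\mathrm{OPT}/\lambda\le(W\beta/\delta)(3K/\theta)^\alpha\le M_0$. We guess these balls, with radii shrunk to client–server distances. Let $U$ be the set of clients that they do not satisfy.

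Each client of $U$ is covered by a tiny ball. By Lemma 2, each component of $G_{\le\sigma}[U]$ stays within distance $\ell/2$ of any of its clients. The tiny balls covering its clients therefore lie in a region of radius $\ell$, and there are at most $2\beta$ of them. No tiny ball covers clients of two components.

For each component we enumerate the sets of at most $2\beta$ balls that satisfy it together with the guessed balls. A knapsack table finds the cheapest combination within the budget. ∎

It remains to assemble the algorithm.

*Proof of Theorem 1.* If $r_{\max}$ is the largest radius of an optimal cover, then $r_{\max}^\alpha\le\mathrm{OPT}\le n\,r_{\max}^\alpha$. As $r_{\max}$ is a client–server distance, there are polynomially many candidates for $\Delta$. For each of them we try all $O(\log n)$ values of $\ell$ and all offsets, and run the dynamic program or the algorithm of Lemma 7 as appropriate.

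We return the cheapest cover with at most $k$ balls that was found, keeping only the largest ball at each server. If none was found, we return $\kappa$ balls that each cover all clients. The running time is $n^{O(\kappa M_0)}$.

Consider the correct guesses. If Lemma 7 applies, we are done by Lemma 1(a). Otherwise Lemmas 5 and 6 and Markov's inequality show that, with probability at least $1/2$, the root has a structured cover $Y$ with $\xi(Y,S)\le\delta\,\mathrm{OPT}$. Since $\ell<\Delta$, Lemma 1 gives
$$\mathrm{cost}(Y)\le(1+3\delta)\mathrm{OPT}=(1+\varepsilon)\mathrm{OPT}\qquad\text{and}\qquad|Y|\le|S|+\delta\,\mathrm{OPT}/\lambda\le k.$$
The dynamic program finds a cover with at most $k$ balls that costs no more than $Y$. ∎

## 4 Hardness of Metric Multi-Cover for large demands

We reduce from Vertex Cover in hypergraphs. Dinur, Guruswami, Khot and Regev [10] proved the following. For every integer $h\ge3$ and every $\zeta>0$, it is NP-hard to distinguish $h$-uniform hypergraphs on $\nu$ vertices that have a vertex cover of size at most $(1/(h-1)+\zeta)\nu$ from those in which every vertex cover has size at least $(1-\zeta)\nu$.

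*Proof of Theorem 2.* Given such a hypergraph, we introduce a server for each vertex and a client for each hyperedge. A server and a client are at distance 3 if the vertex belongs to the hyperedge, and at distance 1 otherwise. Any two servers are at distance 2, and so are any two clients. Every client has demand $\nu-h+1$, and $k=\nu$.

This is a metric. The triangle inequality could only fail for a server and a client at distance 3. But any route between them via a third point includes a step of length 2.

Suppose $V'$ is a vertex cover. Give radius 3 to the servers of $V'$ and radius 1 to all others. Each client is covered by the $\nu-h$ servers outside its hyperedge and by at least one server inside it. So we have a cover of cost at most $\nu+3^\alpha|V'|$.

Conversely, in any cover each client must be covered by a server of its own hyperedge. The servers with radius at least 3 thus form a vertex cover, and each of them costs at least $3^\alpha$.

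It is therefore NP-hard to distinguish
$$\mathrm{OPT}\le\Big(1+3^\alpha\big(\tfrac1{h-1}+\zeta\big)\Big)\nu\qquad\text{from}\qquad\mathrm{OPT}\ge3^\alpha(1-\zeta)\nu.$$
For large $h$ and small $\zeta$, the ratio of these bounds exceeds $3^\alpha-\varepsilon$. ∎

## 5 Conclusions

Metric Multi-Cover has a PTAS in every metric for each fixed bound on the demands, and it has none for unbounded demands unless P = NP. The algorithm shows that a hierarchy with small interfaces, which [11] derives from sparse hubs in the input graph, can also be derived from the sparsity of an unknown solution.

Several questions remain. Our scheme is randomized, and the exponent of its running time is exponential in a polynomial of $\kappa/\varepsilon$. It would be interesting to have a deterministic scheme with a polynomial exponent. For unbounded demands there is a wide gap between the lower bound $3^\alpha$ and the ratios of [5]. Finally, our proof does not allow some clients to be left unsatisfied as outliers, since these could connect the tiny balls into long chains.
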